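\documentclass[12pt,english,a4paper]{smfart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{smfthm}
\usepackage[headings]{fullpage}
\usepackage{amssymb}

\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\ibf}{\mathbf{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\afont}{\mathbf{A}}
\newcommand{\et}{\widetilde{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
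\newcommand{\gfr}{\mathfrak{g}}
\newcommand{\hfr}{\mathfrak{h}}
\newcommand{\dcroc}[1]{[\![ #1 ]\!]}
\newcommand{\dpar}[1]{(\!( #1 )\!)}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\phi}{\varphi}

\NumberTheoremsIn{subsection}

\title[A converse to the field of norms]{A converse to the field of norms \\ in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $E=k\dpar{t}$, where $k$ has characteristic $p$ and $[k:k^p]=p^{n-1}$. For $n=1$, Wintenberger proved that an automorphism of $E$ whose ramification numbers grow like $p^m$ comes from a $\Zp$-extension of a $p$-adic field. We extend this theorem to every $n$. We first show that the action of a $p$-adic Lie group $\Gamma$ on $E$ lifts canonically to characteristic zero, together with Frobenius, as soon as $E$ is cut out in its perfection by a bound on the level of super-H\"older vectors. If $\Gamma$ has dimension $n$ and its ramification grows in the same way in all directions, the lift yields $n$ untilts, counted with multiplicity. When they are distinct, they determine the Galois group of the action up to finite index. We also show that an absolutely simple group that lifts in this way has rank at most $n$, with equality only for the Lie algebra of a Morava stabilizer group modulo its center.
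\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Let $K_\infty/K$ be a totally ramified $p$-adic Lie extension of a $p$-adic field. The field of norms \cite{W83} turns it into an action of its Galois group on a field $k\dpar{t}$ of characteristic $p$. Berger and Rozensztajn \cite{BR22,BR} showed that this action suffices to locate the perfection of $k\dpar{t}$ inside the tilt of $K_\infty$, as a field of super-H\"older vectors. In the other direction, Wintenberger \cite{W80,W04} proved that if $k$ is perfect, every wild automorphism $\sigma$ of infinite order of $k\dpar{t}$ comes from a $\Zp$-extension of a local field (see \cite{K09} for general abelian groups). That field has characteristic zero exactly when the ramification number of $\sigma^{p^m}$ is $O(p^m)$. A growth condition in characteristic $p$ is therefore enough to produce a $p$-adic field.

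Similar actions in several variables underlie relative $(\phi,\Gamma)$-modules \cite{S06,AB08}, multivariable $(\phi,\Gamma)$-modules \cite{CKZ21}, and recent work on the mod $p$ Langlands correspondence for $\GL_2(K)$ \cite{BHHMS}. To our knowledge, no analogue of Wintenberger's theorem was known for them. The purpose of this paper is to prove one. A new feature is that an action in $n$ variables produces $n$ fields of characteristic zero, counted with multiplicity, rather than one.

Here is the setting. Let $k$ be a field of characteristic $p$ with a finite $p$-basis $x_1,\dots,x_{n-1}$, let $E=k\dpar{t}$, and let $x_n=t$. For instance, $E$ can be the completion of the fraction field of $\Fp\dcroc{y_1,\dots,y_n}$ for the order of vanishing at the origin. Let $\Gamma$ be a $p$-adic Lie group that acts continuously and faithfully on $E$, and trivially on its residue field. We shrink $\Gamma$ so that it is uniform, and write $\Gamma_m=\Gamma^{p^m}$. The \emph{level} of an element $f$ of the completed perfection $\et$ of $E$ is
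\[ \ell(f) = \liminf_{m \to +\infty} \ p^{-m} \inf_{g \in \Gamma_m} \val(g(f)-f). \]
The elements of positive level are the super-H\"older vectors of exponent $1$ of \cite{BR}. We call the action \emph{ordinary} if there is a real number $c$ such that $E$ is the set of elements of level $\geq c$ in its perfection. Up to a purely inseparable change of $E$, this holds whenever the basic inequality of the Tate--Sen method does (prop \ref{tatesen}). It also holds for many actions with no apparent arithmetic origin, such as that of any automorphism of the form $y_j \mapsto y_j+y_j^{p+1}+(\text{terms of degree} \geq p+2)$. Our first result is theorem \ref{lift}.

\begin{enonce*}{Theorem A}
An ordinary action lifts to an action on a Cohen ring of $E$ that commutes with a lift of Frobenius. This lift is unique, and it is overconvergent.
\end{enonce*}

The growth condition that replaces Wintenberger's is the following one. Let
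\[ a_m = \inf_{g \in \Gamma_m,\ j} \val\left(\frac{g(x_j)}{x_j}-1\right), \qquad
b_m = \inf_{g_1,\dots,g_n \in \Gamma_m} \val \det \left(\frac{g_i(x_j)}{x_j}-1\right)_{i,j}. \]
The action is \emph{of Sen type} if $a_m=O(p^m)$ and $b_m \sim n \cdot a_m$. It is then ordinary. For $n=1$, the second condition is empty. Let $F$ be the completion of an algebraic closure of $E$, and let $G$ be the group of isometric automorphisms of $F$ that extend an element of $\Gamma$. Let $\cX$ be the Fargues--Fontaine curve of $F$. Its closed points are the untilts of $F$ of characteristic zero up to Frobenius, and they correspond to the lines $\eps^{\Qp}$ of the $\Qp$-vector space $1+\mathfrak{m}_F$. The next statement combines theorems \ref{divisor} and \ref{tower}.

\begin{enonce*}{Theorem B}
An action of Sen type with $\dim \Gamma=n$ determines a $G$-invariant effective divisor $\cD$ of degree $n$ on $\cX$. Each point of $\cD$ gives a tower $K_0 \subset K_1 \subset \cdots$ of complete discretely valued fields of characteristic zero, with compatible actions of an open subgroup of $\Gamma$. The completed union of the $K_m$ is perfectoid, and its tilt is an equivariant extension of $\et$ of degree at most $n$.
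\end{enonce*}

A divisor of degree $1$ is reduced. In general, reducedness can be checked on leading terms in many cases (prop \ref{jets}). For example, $\cD$ is reduced for any $n$ commuting automorphisms such that $\sigma_i(y_j) = y_j+\delta_{ij} y_j^{p+1}$ modulo degree $p+2$. Our main result (theorem \ref{winten}) says that $F$ and $G$ can then be rebuilt from the untilts.

\begin{enonce*}{Theorem C}
In theorem B, assume that $k$ is finitely generated over a perfect field $k_0$ and that $\cD$ is reduced, with points $\eps_1^{\Qp},\dots,\eps_n^{\Qp}$. Then $F$ is the completed algebraic closure of $k_0(\eps_1,\dots,\eps_n)$, and $G$ has finite index in the group of all isometric $k_0$-automorphisms of $F$ that preserve $\cD$.
\end{enonce*}

For $n=1$, the latter group is the absolute Galois group of $W(k_0)[1/p]$, and we get Wintenberger's theorem in characteristic zero. In general, $G$ is commensurable with the Galois group of a point of the product $(\operatorname{Spd} \Qp)^n$.

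Theorem A also restricts the groups that can act. In the last section we prove the following (theorem \ref{simple}), where the rank is taken over $\overline{\mathbf{Q}}_p$.

\begin{enonce*}{Theorem D}
If the action is ordinary and $\operatorname{Lie}\Gamma$ is absolutely simple, its rank is at most $n$. If the rank is $n$, then $\operatorname{Lie}\Gamma = \mathfrak{sl}_1(D)$, where $D$ is a central division algebra over $\Qp$ of invariant $\pm 1/(n+1)$.
\end{enonce*}

Thus no open subgroup of $\operatorname{SL}_{n+1}(\Zp)$ has an ordinary action in $n$ variables. Note that all our results concern the exponent $1$. They do not cover the characteristic $p$ half of Wintenberger's theorem, nor the fields of norms of extensions of dimension $d \geq 2$, for which the exponent is $d$ by \cite{BR}.

For $n=1$, the lifting problem was raised by Berger \cite{B14}. Wei \cite{W26} recently constructed an overconvergent lift for the anticyclotomic extension of $\mathbf{Q}_{p^2}$ with $p$ odd (see \S 1.4 of ibid for a discussion of an earlier claim to the contrary), and Yuan \cite{Y26} showed that the false Tate curve extension of $\Qp$ has no lift for $p$ odd. Like Yuan, we use the deformation theory of Nori and Srinivas \cite{MS87}. Our estimates follow the pattern of \cite{CC98}. We then differentiate the lifted action as in \cite{B02}, and obtain $\cD$ as the locus where the resulting vector fields become dependent. In one variable, the use of the zeros of such a vector field goes back to Lubin \cite{L94}. Viewing tangent spaces as vector bundles on $\cX$ is an idea of Fargues and Scholze \cite{FS21}. Theorem D is modeled on the rank bound of Cantat and Xie \cite{CX18} in characteristic zero.

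\section{Ordinary actions}
\label{secord}

This section takes place in characteristic $p$. Its goal is coro \ref{vanish}, which removes the obstructions to lifting. We keep the notation $E$, $x_j$, $\Gamma$, $\Gamma_m$, $\ell$, $a_m$, $b_m$ of the introduction, with $\val(t)=1$. The prime $p$ is arbitrary. The valuation of a vector or a matrix is the least valuation of its entries. If $T$ is an additive operator, $\val(T)$ is the infimum of the $\val(Tx)-\val(x)$.

We use the following facts from chapters 3 and 4 of \cite{DDMS}. Each element of $\Gamma_m$ is a $p^m$-th power, $[\Gamma,\Gamma_m] \subset \Gamma_{m+1}$, and if $\gamma_1,\dots,\gamma_d$ topologically generate $\Gamma$, then $\Gamma = \gamma_1^{\Zp} \cdots \gamma_d^{\Zp}$ and the $\gamma_i^{p^m}$ topologically generate $\Gamma_m$.

\subsection{Levels of super-H\"older vectors}
\label{sublev}

There is a unique ring homomorphism $E \to E\dcroc{u_1,\dots,u_n}$ that is the identity modulo $u$ and sends $x_j$ to $x_j(1+u_j)$. We write it as $f \mapsto \sum_{\ibf \in \NN^n} D_\ibf(f) u^\ibf$. The $D_\ibf$ preserve $k$ and act termwise on Laurent series, so that $\val(D_\ibf) \geq 0$. Those of order one are the derivations $\partial_j = x_j \cdot \partial/\partial x_j$, whose common kernel is $E^p$. Since $\Gamma$ is pro-$p$ and acts trivially on the residue field, $\val(g-1) \geq 1$ on $E$ for all $g \in \Gamma$.

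\begin{lemm}
\label{taylor}
If $g \in \Gamma$ and $f \in E$, then $g(f) = \sum_\ibf D_\ibf(f) \cdot (g(x)/x-1)^\ibf$.
\end{lemm}

\begin{proof}
Both sides are continuous ring homomorphisms. They agree on the $x_j$, and they agree modulo $t$ on $k$. Hence they agree modulo $t^{p^m}$ on $k^{p^m}[x_1,\dots,x_{n-1}]=k$, for all $m$.
\end{proof}

It follows that $a_m = \inf_{g \in \Gamma_m} \val(g-1)$. Since $g^p-1=(g-1)^p$, the sequence $a_m/p^m$ increases to a limit $c \in [1,+\infty]$, which is the minimum of $\ell$ on $E$. We have $\ell(f^p)=p \cdot \ell(f)$, and the elements of level at least a given number form a $\Gamma$-stable field. The definitions of the introduction can therefore be restated as follows.

\begin{defi}
\label{deford}
The action is ordinary if $c<+\infty$ and $\ell(f)<pc$ for all $f \in E \setminus E^p$. It is of Sen type if $c<+\infty$ and $b_m/p^m \to nc$.
\end{defi}

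Both conditions pass from $\Gamma$ to $\Gamma_m$.

\begin{prop}
\label{senord}
An action of Sen type is ordinary.
\end{prop}

\begin{proof}
Take $f \in E \setminus E^p$, so that the column $\partial f=(\partial_j f)_j$ is nonzero. Choose $g_1,\dots,g_n \in \Gamma_m$ such that the determinant of $Z=(g_i(x_j)/x_j-1)_{i,j}$ has valuation $b_m$. By Cramer's rule, $\val(Z \cdot \partial f) \leq b_m-(n-1)a_m+\val(\partial f) = cp^m+o(p^m)$. By lemma \ref{taylor}, the column $(g_i(f)-f)_i$ differs from $Z \cdot \partial f$ by a term of valuation $\geq 2a_m+\val(f)$. Hence $\ell(f)=c$.
\end{proof}

The next proposition is not needed later. It shows that ordinary actions account for all the cases in which $E$ can be recovered as in \cite{BR22}, or to which the Tate--Sen method applies.

\begin{prop}
\label{tatesen}
Assume that one of the following conditions holds.
\begin{enumerate}
\item In the notation of \cite{BR}, we have $E = \et^{\Gamma\text{-}1\text{-}\mathrm{sh},\lambda}$ for some $\lambda$.
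\item There is a constant $\kappa$ such that for all $f \in E/E^p$, some $g \in \Gamma$ satisfies $\val(g(f)-f) \leq \val(f)+\kappa$ in $E/E^p$.
\end{enumerate}
Then the action is ordinary on a $\Gamma$-stable field $E'$ with $E^{p^j} \subset E' \subset E$ for some $j$.
\end{prop}

\begin{proof}
We first check that $\ell$ is bounded on $E \setminus E^p$. In case (1), it is bounded by $p^{\lambda+1}$. In case (2), the $dp^m$-th power of the augmentation ideal of $\Fp[\Gamma/\Gamma_m]$ is zero, where $d=\dim \Gamma$ (chapter 7 of \cite{DDMS}). Applying (2) $dp^m$ times, we find $g \in \Gamma_m$ such that $\val(g(f)-f) \leq \val(f)+d \kappa p^m$ in $E/E^p$, so that $d\kappa$ is a bound.

For $j \gg 0$, the field $E'=\{f \in E,\ \ell(f) \geq p^j c\}$ is therefore contained in $E^p$, and it contains $E^{p^j}$. If $f \in E'$ is not a $p$-th power in $E'$, then $f^{1/p} \in E \setminus E'$, so that $\ell(f)<p \cdot p^j c$.
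\end{proof}

\subsection{Examples}
\label{subex}

If $k_0$ is a perfect field, let $E_n$ be the completion of the fraction field of $k_0\dcroc{y_1,\dots,y_n}$ for the order of vanishing at the origin. We take $t=y_n$, and $x_j=y_j/y_n$ for $j<n$. By lemma \ref{taylor}, the Sen type condition can be tested with the $y_j$ in place of the $x_j$.

\begin{exem}
\label{exsen}
The following actions are of Sen type.
\begin{enumerate}
\item The action on the field of norms of a totally ramified $\Zp$-extension of a $p$-adic field.
\item The action of $(b,a) \in p^2\Zp^{n-1} \rtimes (1+p^2\Zp)$ on $\Fp(x_1,\dots,x_{n-1})\dpar{t}$ by $x_j \mapsto (1+t)^{b_j} x_j$ and $1+t \mapsto (1+t)^a$, as in \cite{S06,AB08}. Here $a_m=p^{m+2}-1$ and $b_m \leq np^{m+2}$.
\item The action of $\exp(p^2 \mathfrak{l}) \subset \GL_n(\Zp)$ on $E_n$ by monomial substitutions in the $1+y_j$, where $\mathfrak{l}$ is $\mathfrak{gl}_n(\Zp)$, or $\mathfrak{sl}_n(\Zp)$ with $n \geq 2$, or $\OO_K$ with $K/\Qp$ unramified of degree $n$ as in \cite{BHHMS}. Indeed, $\exp(p^m \alpha)$ moves $y$ by $\alpha \cdot (y_j^{p^m})_j$ plus higher terms.
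\end{enumerate}
\end{exem}

\begin{exem}
\label{exgen}
If $\sigma(y_j) = y_j+y_j^{p+1}$ modulo degree $p+2$ for all $j$, the action of $\sigma^{\Zp}$ on $E_n$ is ordinary. Indeed, $\sigma-1$ induces a derivation of degree $p$ of the graded ring $\gr E_n$, which acts on $y^\ibf \cdot (\gr E_n)^p$ as multiplication by $\sum_j i_j y_j^p$. No power of this derivation kills an element outside $(\gr E_n)^p$, so that $\ell(f)=p$ for all $f \in E_n \setminus E_n^p$.
\end{exem}

\subsection{Slow and fast $\Gamma$-modules}
\label{subslow}

From now on, the action is ordinary. A $\Gamma$-module is a finite dimensional $E$-vector space $M$ with a continuous semilinear action of $\Gamma$. We give it the valuation attached to a $\Gamma$-stable lattice. For $M \neq 0$, let $a_m(M)$ be the infimum of $\val(g-1)$ on $M$, for $g \in \Gamma_m$. It is the minimum of $a_m$ and of the $\val(\operatorname{Mat}(g)-1)$ in a basis of the lattice, so that $a_m(M^\vee)=a_m(M)$. The sequence $a_m(M)/p^m$ increases to a limit $c(M) \in \left]0,c\right]$, which is independent of the lattice. If the $\gamma_i$ generate $\Gamma$, then
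\begin{equation}
\label{specval}
c(M) = \min_i \lim_{r \to +\infty} \val((\gamma_i-1)^r)/r.
\end{equation}

\begin{defi}
We say that $M$ is slow if $c(M)=c$, and fast if none of its irreducible subquotients is slow.
\end{defi}

Both properties are preserved by duality. By (\ref{specval}), an extension of slow modules is slow. The next lemma is an analogue of the Dwork--Robba decomposition of a differential module by radii of convergence.

\begin{lemm}
\label{spectral}
If $M$ is irreducible and $s=c(M)<c$, there exists $\gamma \in \Gamma$ such that $\gamma-1$ is bijective on $M$ and $\val((\gamma-1)^{-r}) \geq -sr-o(r)$.
\end{lemm}

\begin{proof}
Let $\gamma$ achieve the minimum in (\ref{specval}), and take $s<s'<\min(c,ps)$. The set of $x \in M$ such that $\val(\gamma^{p^m}x-x) \geq s'p^m-o(p^m)$ is an $E$-subspace because $s'<c$. It is $\Gamma$-stable because $[\Gamma,\Gamma_m] \subset \Gamma_{m+1}$ and $s'<ps$. It cannot contain a basis of $M$ because $s'>s$. It is therefore zero.

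Let $h=\dim M$ and $T=\gamma^{p^m}-1$. Let $B$ be the $E$-linear map that agrees with $T$ on a basis of the lattice, so that $\val(B) \geq \val(T)$ and $\val(T-B) \geq a_m$. Let $\alpha=s'p^m$, and write $M=M_1 \oplus M_2$ where the eigenvalues of $B$ have valuation $\leq \alpha$ on $M_1$ and $\geq \beta$ on $M_2$, for some $\beta \in \left]\alpha,\alpha+1\right]$. Let $\eta=\beta-\val(T)=(s'-s)p^m+o(p^m)$, and for $x_i \in M_i$ let
\[ \val'(x_1+x_2) = \inf_{r \geq 0} \min\left( \val(B^{-r}x_1)+r\alpha,\ \val(B^r x_2)-r\beta \right). \]
By the Cayley--Hamilton theorem, we can restrict to $r<h$. A B\'ezout relation between the characteristic polynomials of $t^{-\val(T)}B$ on $M_1$ and $M_2$, whose resultant has valuation $\leq h^2\eta$, shows that the projections on $M_1$ and $M_2$ have valuation $\geq -h^2\eta$. By Cramer's rule, $\val(B^{-1}) \geq -\alpha-h\eta$ on $M_1$. Hence $\val-2h^2\eta \leq \val' \leq \val$. If $s'$ is close enough to $s$ and $m \gg 0$, we get $\val'(T-B) \geq a_m-2h^2\eta \geq \beta$.

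Write $T=(T_{ij})$ in blocks. The block $T_{11}$ is bijective with $\val'(T_{11}^{-1}) \geq -\alpha$, and the three others satisfy $\val' \geq \beta$. The map $P \mapsto T_{11}^{-1}(PT_{21}P+PT_{22}-T_{12})$ is thus a contraction on the set of additive maps $P : M_2 \to M_1$ with $\val'(P) \geq 0$. The graph of its fixed point is stable under $T$, and $\val'(T) \geq \beta$ on this graph. By the first paragraph, $M_2=0$. Hence $T=T_{11}$ and $\val((\gamma-1)^{-r}) \geq -s'r-O(1)$. We conclude by letting $s'$ tend to $s$.
\end{proof}

We say that a valued group $M$ with an isometric action of $\Gamma$ is \emph{$\kappa$-acyclic} if $M^\Gamma=0$ and every bounded cocycle $z : \Gamma \to M$ is the coboundary of some $x$ with $\val(x) \geq \inf_g \val(z(g))-\kappa$. The constants $\kappa$ add up in extensions. As in \cite{Ke16}, one well chosen element of $\Gamma$ controls the cohomology even though it is not central.

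\begin{prop}
\label{acyclic}
If $M$ is fast and $L$ is slow, then $L \otimes_E M$ is $\kappa$-acyclic for some $\kappa$. Given $M$, the same $\kappa$ works for all $L$ such that $a_m(L)=a_m$ for all $m$.
\end{prop}

\begin{proof}
We can assume that $M$ is irreducible. Take $s$ and $\gamma$ as in lemma \ref{spectral}, and $s<s'<\min(c,ps)$. Fix $m$ such that $a_m(L)>s'p^m$ and $\val((\gamma-1)^{-p^m}) \geq -s'p^m$ on $M$. A basis of the lattice of $L$ identifies $L \otimes M$ with a sum of copies of $M$, and the two actions of $\gamma^{p^m}$ differ by an operator of valuation $\geq a_m(L)$. Hence $\gamma-1$ is bijective on $L \otimes M$, and $\val((\gamma-1)^{-p^j}) \geq -s'p^j$ there for all $j \geq m$. In particular $\val((\gamma-1)^{-1}) \geq -\kappa$ with $\kappa=s'p^m$.

It remains to show that a bounded cocycle $z$ with $z(\gamma)=0$ is zero. For $g \in \Gamma$, we have $z(g^{p^{j+1}}) = \prod_{i \leq j}(g^{p^i}-1)^{p-1} z(g)$, so that $\val(z(h)) \geq sp^{j+1}-o(p^j)$ uniformly for $h \in \Gamma_{j+1}$. Now write $\gamma^{p^j}g=g\gamma^{p^j}h$ with $h \in \Gamma_{j+1}$. The cocycle relation gives $(\gamma^{p^j}-1)z(g)=g\gamma^{p^j}z(h)$, so that $\val(z(g)) \geq (ps-s')p^j-o(p^j)$ for all $j$. Hence $z(g)=0$.
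\end{proof}

\begin{prop}
\label{qfast}
The $\Gamma$-module $Q=E^{1/p}/E$ is fast.
\end{prop}

\begin{proof}
Otherwise, $Q$ has a submodule that is an extension of a slow module $L \neq 0$ by a fast module $M$. This extension splits, by prop \ref{acyclic} applied to $L^\vee \otimes M$. The preimage of $L$ in $E^{1/p}$ is an extension of slow modules, so that all its elements have level $\geq c$. This contradicts the assumption that the action is ordinary.
\end{proof}

Let $\Theta=\oplus_j E \cdot \partial_j$ be the $\Gamma$-module of derivations of $E$. Since $\dlog g(x_j) = \dlog x_j+\dlog(g(x_j)/x_j)$, the $\partial_j$ span a stable lattice and $a_m(\Theta)=a_m$. The same holds for the pullbacks $\Theta_i$ of $\Theta$ by the $i$-th power of the Frobenius map $\phi$.

\begin{coro}
\label{vanish}
There exists $\kappa \geq 1$ such that $\Theta_i \otimes_E (E^{1/p^r}/E)$ is $\kappa$-acyclic for all $i \geq 0$ and $r \geq 1$.
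\end{coro}

\begin{proof}
Here $E^{1/p^r}/E$ has the quotient valuation. The map $\phi^j$ identifies $\Theta_i \otimes (E^{1/p^{j+1}}/E^{1/p^j})$ with $\Theta_{i+j} \otimes Q$, and multiplies valuations by $p^j$. By props \ref{acyclic} and \ref{qfast}, this subquotient is $\kappa_0/p^j$-acyclic for a constant $\kappa_0$. We sum over $j$.
\end{proof}

\begin{rema}
Prop \ref{acyclic} applied to $Q^\vee$ gives an equivariant $E$-linear projector $E^{1/p} \to E$. Composing its Frobenius twists gives a continuous equivariant projector $\et \to E$. Ordinary actions therefore have Tate traces, unlike the Lubin--Tate actions of height $\geq 2$ in \S 3.2 of \cite{BR}.
\end{rema}

\section{The canonical lift}
\label{seclift}

We construct the lift as a subring of the ring of Witt vectors $W(E)$, one power of $p$ at a time, while keeping track of valuations.

\subsection{Cohen subrings}
\label{subcohen}

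If $a=\sum_{r \geq 0} p^r[a_r] \in W(F)$ and $N>0$, let $w_N(a)=\inf_r (\val(a_r)+rN)$. We call $a$ overconvergent if $w_N(a)>-\infty$ for some $N$. We have $w_N(a+b) \geq \min(w_N(a),w_N(b))$ and $w_N(ab) \geq w_N(a)+w_N(b)$ and $w_{pN}(\phi(a))=p \cdot w_N(a)$. If $a,b \in F$, then
\begin{equation}
\label{carry}
w_N([a]+[b]-[a+b]) \geq \min(\val(a),\val(b))+N.
\end{equation}

\begin{lemm}
\label{digits}
If $s : E \to W(E)$ is a set-theoretic section such that $w_N(s(f)) \geq \val(f)$ for all $f$, then $w_N(\sum_r p^r s(f_r)) = \inf_r (\val(f_r)+rN)$.
\end{lemm}

\begin{proof}
The inequality $\geq$ is clear. If $r$ is the first index at which $\val(f_r)+rN$ falls below a given bound, the $r$-th digit of the sum has valuation $\val(f_r)$.
\end{proof}

Let $\Lambda$ be a Cohen ring of $k$, with lifts $X_1,\dots,X_{n-1}$ of the $x_j$, and let $\afont_0$ be the $p$-adic completion of $\Lambda\dpar{X_n}$. The lift of Frobenius $X_j \mapsto X_j^p$ embeds $\afont_0$ in $W(E)$, with $\Lambda \subset W(k)$ and $X_j=[x_j]$. If $f \in E$, let $\hat{f} \in \afont_0$ be obtained by lifting each nonzero coefficient, so that $w_N(\hat{f}-[f]) \geq \val(f)+N$. By lemma \ref{digits}, $w_N(\sum_i \lambda_i X_n^i)=\inf_i(i+N\val_p(\lambda_i))$. The operators $D_\ibf$ and $\partial_j$ are defined on $\afont_0$ as they were on $E$, and they do not decrease $w_N$.

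Let $V^r=W(E) \cap p^rW(F)$. The map $b \mapsto p^r[b]$ identifies $E^{1/p^r}$ with $V^r/V^{r+1}$. A \emph{Cohen subring} of $W(E)$ or of $W(E)/V^r$ is the image of a ring homomorphism from $\afont_0$ that lifts the identity of $E$. For $u \in (V^1)^n$, one such homomorphism is
\[ \iota_u(f)=\sum_\ibf D_\ibf(f) u^\ibf. \]
Automorphisms of $E$ lift to $\afont_0$, so that $\Gamma$ permutes the Cohen subrings.

\begin{lemm}
\label{torsor}
If $r \geq 1$, the Cohen subrings $A$ of $W(E)/V^{r+1}$ above a given Cohen subring of $W(E)/V^r$ form a torsor under $\Theta \otimes (E^{1/p^r}/E)$, where a derivation $\delta : E \to E^{1/p^r}$ sends $A$ to $\{a+p^r[\delta(\overline{a})],\ a \in A\}$.
\end{lemm}

\begin{proof}
Fix a homomorphism from $\afont_0$ onto the given ring, lifting the identity of $E$. Since $\afont_0$ is formally smooth over $\Zp$, it lifts to $W(E)/V^{r+1}$, and also to each $A$. The lifts to $W(E)/V^{r+1}$ form a torsor under the derivations $E \to E^{1/p^r}$. Two of them have the same image if and only if they differ by a derivation with values in $E$.
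\end{proof}

\subsection{Construction of the lift}
\label{sublift}

\begin{theo}
\label{lift}
Assume that the action is ordinary.
\begin{enumerate}
\item There is a unique $\Gamma$-stable Cohen subring $\afont$ of $W(E)$, and $\phi(\afont) \subset \afont$.
\item Every Cohen ring of $E$ with commuting lifts of $\phi$ and of the action of $\Gamma$ is canonically isomorphic to $\afont$.
\item There exist $N_0 \geq 2$ and $u \in (V^1)^n$ such that $\afont=\iota_u(\afont_0)$ and $w_N(u) \geq N/2$ for all $N \geq N_0$. The map $\iota_u$ preserves $w_N$ for $N \geq N_0$, so that the resulting actions of $\phi$ and $\Gamma$ on $\afont_0$ preserve the overconvergent series.
\end{enumerate}
\end{theo}

\begin{proof}
Take $\kappa$ as in coro \ref{vanish}, and let $N_0=2\kappa$ and $w=w_{N_0}$. For $r \geq 1$, let
\begin{gather*}
\cP=\{a \in V^1,\ w(a) \geq \kappa\}, \qquad \cS=W(\OO_E)+\cP, \qquad \cI_r=\{a \in V^r,\ w(a) \geq 2\kappa\}, \\
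\cJ_r=\{p^r[b] \text{ with } b \in E^{1/p^r} \text{ and } w(p^r[b]) \geq \kappa\}+\cI_{r+1}.
\end{gather*}
The set $\cS$ is a ring. By (\ref{carry}), $\cI_r \subset \cJ_r \subset \cP$ are ideals of $\cS$, and $\cP \cJ_r \subset \cI_{r+1}$. These ideals are $\Gamma$-stable and closed for the topology defined by the $V^r$. The ring $\afont_0 \cap \cS = \Lambda\dcroc{X_n}+(\afont_0 \cap \cP)$ is stable under the $D_\ibf$. Consider the following condition on $u \in \cP^n$.

\smallskip
$(H_r)$ The ring $\iota_u(\afont_0)$ is $\Gamma$-stable modulo $V^r$, and for all $g \in \Gamma$ and all $j$ there exists $f \in \afont_0 \cap \cS^\times$ such that $g(\iota_u(X_j))/\iota_u(X_jf) \in 1+\cI_r$.
\smallskip

Condition $(H_1)$ holds for $u=0$, with $f$ a lift of $g(x_j)/x_j$ to $\Lambda\dcroc{X_n}$. Assume that $u$ satisfies $(H_r)$, and let $A$ be the image of $\iota_u(\afont_0)$ modulo $V^{r+1}$. By lemma \ref{torsor}, $g(A)$ is the translate of $A$ by some $z(g) \in \Theta \otimes (E^{1/p^r}/E)$, and $z$ is a cocycle. If the quotient in $(H_r)$ is $1+p^r[e]$ modulo $V^{r+1}$, the value of $z(g)$ on $\dlog g(x_j)$ is $e$ modulo $E$. Hence $\val(z(g))+rN_0 \geq 2\kappa$ for all $g$. By coro \ref{vanish}, there is a derivation $\delta : E \to E^{1/p^r}$ with $\val(\delta(x_j)/x_j)+rN_0 \geq \kappa$ for all $j$, such that the translate of $A$ by $\delta$ is $\Gamma$-stable. This translate is the image of $\iota_{u'}$, where $u'_j=u_j+p^r[\delta(x_j)/x_j] \in u_j+\cJ_r$.

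We claim that $u'$ satisfies $(H_{r+1})$. Since $D_\ibf(f) \in \cS$ for all $\ibf$, we have $\iota_{u'}(f) \equiv \iota_u(f)$ modulo $\cJ_r$. Therefore $g(\iota_{u'}(X_j))/\iota_{u'}(X_jf)$ belongs to $1+\cJ_r$, say to $1+p^r[b]+\cI_{r+1}$. Since $\iota_{u'}(\afont_0)$ is $\Gamma$-stable modulo $V^{r+1}$, we have $b \in E$. Moreover $\iota_{u'}(p^r\hat{b}) \equiv p^r\hat{b} \equiv p^r[b]$ modulo $\cI_{r+1}$. Replacing $f$ by $f \cdot (1+p^r\hat{b})$ proves the claim.

In the limit, we get $u \in \cP^n$ such that $\afont=\iota_u(\afont_0)$ is $\Gamma$-stable. If $N \geq N_0$, then $w_N(u) \geq \kappa+N-N_0 \geq N/2$, and $\iota_u$ preserves $w_N$ by lemma \ref{digits}. The uniqueness of $\afont$ follows from lemma \ref{torsor} and the absence of invariants in coro \ref{vanish}.

We now show by induction on $r$ that $\phi(\afont) \subset \afont+V^r$. This is clear for $r=1$. If it holds for $r$, the class of $\phi(a)$ in $(\afont+V^r)/(\afont+V^{r+1})=E^{1/p^r}/E$ depends only on $\overline{a} \in E$, and it is a $\Gamma$-equivariant derivation along $\phi : E \to E$. It is thus an invariant of $\Theta_1 \otimes (E^{1/p^r}/E)$, hence zero. This proves (1) and (3).

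Finally, a Cohen ring with a lift of Frobenius has a canonical $\phi$-equivariant embedding into $W(E)$ (Cartier's map). This embedding respects every automorphism that commutes with the lift of Frobenius, so that (2) follows from (1).
\end{proof}

From now on we identify $\afont_0$ with $\afont$ by means of $\iota_u$, so that $\Lambda$, $X_j$ and $\hat{f}$ denote their images in $\afont$. For $N \geq N_0$ and $\lambda \in \Lambda$ and $f \in E^\times$, we then have
\begin{equation}
\label{close}
w_N(\lambda-[\overline{\lambda}]) \geq N/2, \qquad w_N(X_j/[x_j]-1) \geq N/2, \qquad w_N(\hat{f}/[f]-1) \geq N/2.
\end{equation}

\section{Untilting}
\label{secunt}

The lifted action can be differentiated. We show that this gives a map of vector bundles on $\cX$, and that the points where it degenerates are the untilts of theorem B.

\subsection{The action of the Lie algebra}
\label{sublie}

In what follows, $I \subset \left]0,+\infty\right[$ is a compact interval with rational endpoints. Let $w_I=\min_{N \in I} w_N$, and let $B_I=B_I(F)$ be the completion of $W(\OO_F)[1/p,1/[t]]$ for $w_I$. It contains the $a \in W(F)$ such that $w_N(a)>-\infty$ for some $N<\min I$, and $\phi$ maps $B_I$ onto $B_{pI}$. The same definition applies to any complete perfect field containing $t$.

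\begin{theo}
\label{ffcurve}
The following statements hold.
\begin{enumerate}
\item The ring $B_I$ is a principal ideal domain, on which the $w_N$ with $N \in I$ are multiplicative. Its maximal ideals $y$ are generated by the elements $p-[a]$ with $\val(a) \in I$. The quotient $\theta_y : B_I \to C_y$ is an untilt of $F$, and the closed points of $\cX$ are the $\phi$-orbits of such $y$.
\item A compatible family of elements $f \in B_I$, for $\min I \gg 0$, with $\phi(f)=p^rf$, is a section of $\OO(r)$ on $\cX$. If $r \geq 1$ and $f \neq 0$, then $f$ is a product of $r$ elements $\log[\eps]$ with $\eps \in 1+\mathfrak{m}_F$. The divisor of $\log[\eps]$ is a single point, and this identifies the closed points with the lines $\eps^{\Qp}$.
\item The kernel of $\phi-1 : B_{[N,pN]} \to B_{[pN,pN]}$ is $\Qp$.
\item If $U \in \GL_n(W(F))$ is overconvergent, there exists $P \in \GL_n(W(F))$ such that $P$ and $P^{-1}$ are overconvergent and $U\phi(P)=P$.
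\item If the stabilizer $H_y$ of $y$ in $H=\Gal(E^{\mathrm{sep}}/E)$ has finite index, then $\theta_y(B_I(\et))$ is a perfectoid field whose tilt is $F^{H_y}$.
\end{enumerate}
Items (1--4) remain true for every complete algebraically closed extension of $F$.
\end{theo}

\begin{proof}
See chapters 2 and 6 of \cite{FF18} for (1) and (2), \S II.2 of \cite{FS21} for (3), \S 8.5 of \cite{KL15} for (4), and chapter 3 of \cite{FF18} for (5).
\end{proof}

Assume that $\min I>N_0$, and let $\cR_I$ be the closure of $\Lambda[1/p][X_n^{\pm 1}]$ in $B_I$. By theorem \ref{lift}, it is the ring of analytic functions on a closed annulus over the field $\Lambda[1/p]$. In particular it is a principal ideal domain, whose maximal ideals are generated by irreducible polynomials in $X_n$. It is also the closure of $\{a \in \afont,\ w_{N_0}(a)>-\infty\}[1/p]$, so that it is $\Gamma$-stable and $\phi(\cR_I) \subset \cR_{pI}$.

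\begin{lemm}
\label{taylortwo}
Let $F'$ be a complete algebraically closed extension of $F$, and let $\beta : \cR_I \to B_I(F')$ be a continuous ring homomorphism. Assume that there exists $\eta>0$ such that $w_I(\beta(\lambda)-\lambda) \geq \eta$ for all $\lambda \in \Lambda$ and $w_I(\beta(X_j)/X_j-1) \geq \eta$ for all $j$. Then $\beta(f)=\sum_\ibf D_\ibf(f) \cdot (\beta(X)/X-1)^\ibf$ for all $f \in \cR_I$.
\end{lemm}

\begin{proof}
We argue as in lemma \ref{taylor}, using the fact that $\Lambda/p^m$ is generated as a ring by $X_1,\dots,X_{n-1}$ and the $p^m$-th powers.
\end{proof}

The same fact shows that the $\partial_j$ are a basis of the module of continuous derivations of $\cR_I$. By (\ref{close}), lemma \ref{taylortwo} applies to each $g \in \Gamma$, and gives
\begin{equation}
\label{opnorm}
w_N(g(f)-f) \geq w_N(f)+\min(a_0,N/2) \quad \text{for } f \in \cR_I \text{ and } N \in I.
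\end{equation}
Hence $g^{p^m} \to 1$ in operator norm, uniformly in $g$, and the action of $\Gamma$ on the $\Qp$-Banach algebra $\cR_I$ is analytic. Its derivative is an injective homomorphism from $\gfr=\operatorname{Lie}\Gamma$ to the Lie algebra of continuous derivations of $\cR_I$. These derivations are spanned by the operators $\log g$, so that they commute with $\phi$ and with restriction to smaller intervals.

Let $\nabla_1,\dots,\nabla_d$ be a basis of $\gfr$, and write $\nabla_i=\sum_j \Xi_{ij}\partial_j$, so that $\Xi_{ij}=\nabla_i(X_j)/X_j$.

\begin{prop}
\label{anchor}
There is a map of vector bundles $\rho : \gfr \otimes_{\Qp} \OO_\cX \to \OO(1)^n$ whose matrix on $B_I$, for $\min I \gg 0$, is $\Xi P$ with $P \in \GL_n(B_I)$.
\end{prop}

\begin{proof}
Write $\phi(X_j)=X_j^p(1+ph_j)$ with $h_j \in \afont$, and let $U_{ij}=\partial_i(\phi(X_j))/(p \cdot \phi(X_j))$. The matrix $U$ has overconvergent entries in $\afont$. Since $\gfr$ commutes with $\phi$, we have $\phi(\Xi)=p \cdot \Xi U$. Modulo $p$, the columns of $U$ are the coordinates of the forms $\dlog x_j+d\overline{h}_j$. Their wedge product differs by an exact form from $\dlog x_1 \wedge \cdots \wedge \dlog x_n$, which is fixed by the Cartier operator and hence not exact. Therefore $U$ is invertible. With $P$ as in theorem \ref{ffcurve} (4), we have $\phi(\Xi P)=p \cdot \Xi P$, so that the entries of $\Xi P$ are sections of $\OO(1)$.
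\end{proof}

\subsection{Actions of Sen type}
\label{subsen}

We now compare $\Xi$ with the action in characteristic $p$. Fix a rational number $N_1>\max(N_0,2a_0)$. If $g \in \Gamma$, then $w_{N_1}((g-1)^r(X_j)/X_j) \geq ra_0$ by (\ref{opnorm}). Separating the first digit from the others, we get for $N \geq N_1$
\begin{equation}
\label{logexp}
\frac{(\log g)(X_j)}{X_j} = \sum_{r \geq 1} \frac{(-1)^{r-1}}{r}\left( \left[\frac{(g-1)^r(x_j)}{x_j}\right]+e_r \right), \qquad w_N(e_r) \geq ra_0+N-N_1.
\end{equation}
The $r$-th term of this series satisfies $w_N \geq ra_0-N\val_p(r)$.

\begin{theo}
\label{divisor}
If the action is of Sen type, the cokernel of $\rho$ is a torsion sheaf of length at most $n$, whose support is $G$-stable. If in addition $\dim \Gamma=n$, the divisor $\cD$ of $\det \rho$ is $G$-invariant and has degree $n$.
\end{theo}

\begin{proof}
Replacing $\Gamma$ by some $\Gamma_m$ changes neither $\afont$ nor $\rho$, so we can assume that $nc<(n+\frac{1}{2p})a_0$. Take $m \gg 0$ and $N=(1-\frac{1}{2p})a_0p^m$. The function $r \mapsto ra_0-N\val_p(r)$ is minimal at $r=p^m$, and its other values exceed the minimum by at least $a_0p^m/2p$. By (\ref{logexp}), for all $g \in \Gamma$,
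\[ w_N\left( p^m \cdot \frac{(\log g)(X_j)}{X_j}-\left[\frac{g^{p^m}(x_j)}{x_j}-1\right] \right) \geq \left(1+\frac{1}{2p}\right)a_0p^m. \]
Choose $g_1,\dots,g_n \in \Gamma$ such that $f=\det(g_i^{p^m}(x_j)/x_j-1)$ has valuation $b_m$. By (\ref{carry}),
\[ w_N\left( p^{mn}\det\left((\log g_i)(X_j)/X_j\right)-[f] \right) \geq \left(n+\frac{1}{2p}\right)a_0p^m>b_m. \]
Hence some $n \times n$ minor of $\Xi$ is nonzero. The corresponding minor of $\Xi P$ is a nonzero section of $\OO(n)$, which has $n$ zeros counted with multiplicity. This gives the length and the degree.

The ideal of $\cR_I$ generated by the $n \times n$ minors of $\Xi$ is the Fitting ideal of the quotient of the module of continuous derivations by $\cR_I \cdot \gfr$. It therefore depends only on the action, and is $\Gamma$-stable. This gives the invariance under $G$.
\end{proof}

\subsection{Equivariant towers}
\label{subtow}

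Let the action be of Sen type, and let $y$ be a maximal ideal of $B_I$, with $\min I \gg 0$, at which $\rho$ is not surjective. Let $G_y$ be its stabilizer in $G$, and let $\Gamma_y=G_y/H_y$. Since $G$ preserves the $w_N$, theorem \ref{divisor} implies that $[\Gamma:\Gamma_y] \cdot [H:H_y]=[G:G_y] \leq n$. For $m \geq 0$, let
\[ K_m=\theta_y(\phi^{-m}(\cR_{p^mI})) \subset C_y. \]

\begin{theo}
\label{tower}
The $K_m$ form a tower of finite extensions of complete discretely valued fields of characteristic zero, with compatible actions of $\Gamma_y$. The completion of their union is a perfectoid field, whose tilt is $\Gamma_y$-equivariantly isomorphic to the extension $F^{H_y}$ of $\et$.
\end{theo}

\begin{proof}
The kernel of $\theta_y \circ \phi^{-m}$ on $\cR_{p^mI}$ contains the $n \times n$ minors of $\Xi$, so that it is a nonzero prime ideal. Hence $K_m$ is a finite extension of the image of $\Lambda[1/p]$. By (\ref{close}), its residue field is finite over $k^{1/p^m}$. We have $K_m \subset K_{m+1}$ because $\phi(\cR_{p^mI}) \subset \cR_{p^{m+1}I}$, and this extension is finite because the residue extension is. The group $G_y$ preserves $K_m$, and $H_y$ acts trivially on it.

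If $f \in E$ and $j \geq 0$, then (\ref{close}) implies that $\phi^{-m-j}(\hat{f})^{p^m} \to [f^{1/p^j}]$ in $B_I$ as $m \to +\infty$. The union of the $\phi^{-m}(\cR_{p^mI})$ is therefore a dense subring of $B_I(\et)$. We conclude by theorem \ref{ffcurve} (5).
\end{proof}

\begin{rema}
\label{galois}
The group $\Gamma_y$ acts on each $K_m$ through a finite quotient if and only if $\rho$ vanishes at $y$. In that case, $\cup_m K_m$ is a Galois extension with group $\Gamma_y$ of its fixed field, as in the usual field of norms. This never happens if $\Gamma=\Zp^n$ with $n \geq 2$. Indeed, if $\pi$ generates $y \cap \cR_I$ and $\nabla_i=\pi\xi_i$, the $\xi_i$ are a basis of the derivations at $\pi$ because $\deg \cD=n$. The brackets $[\nabla_i,\nabla_j] \equiv \pi(\xi_i(\pi)\xi_j-\xi_j(\pi)\xi_i) \bmod \pi^2$ then cannot all be zero. This is why theorem C involves several untilts at once.
\end{rema}

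\section{Wintenberger's theorem in $n$ variables}
\label{secwin}

In this section, the action is of Sen type and $\dim \Gamma=n$. Let $\Delta=\det \Xi$. By theorems \ref{ffcurve} and \ref{divisor}, there exist $\eps_1,\dots,\eps_n \in 1+\mathfrak{m}_F$ such that
\begin{equation}
\label{factor}
\Delta \cdot \det P=\log[\eps_1] \cdots \log[\eps_n],
\end{equation}
and the points of $\cD$ are the lines $\eps_i^{\Qp}$.

\subsection{Reduced divisors}
\label{subred}

If $\alpha$ is a matrix, let $\alpha^{(q)}$ be the matrix of the $q$-th powers of its entries. The field $E_n$ was defined in \S \ref{subex}.

\begin{prop}
\label{jets}
Let $\sigma_1,\dots,\sigma_n$ be commuting $k_0$-automorphisms of $k_0\dcroc{y_1,\dots,y_n}$. Assume that $\sigma_i(y_j)=y_j+\alpha_{ij}y_j$ modulo degree $c+2$, where the $\alpha_{ij}$ are homogeneous polynomials of degree $c \geq 1$ that are $p$-th powers.
\begin{enumerate}
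\item If $\det \alpha \neq 0$, the $\sigma_i$ generate an action of $\Zp^n$ on $E_n$ that is of Sen type.
\item If in addition $\alpha^{-1}\alpha^{(p)}$ has $n$ distinct eigenvalues, then $\cD$ is reduced.
\end{enumerate}
\end{prop}

\begin{proof}
Passing from the $y_j$ to the $x_j$ multiplies $\alpha$ on the right by an element of $\GL_n(\Fp)$, which does not affect the hypotheses. We make this change. The operator $\sigma_i-1$ induces a derivation of degree $c$ of $\gr E_n$ that kills $p$-th powers, so that $(\sigma_i-1)^r(x_j)/x_j=\alpha_{ij}^r$ up to terms of valuation $>rc$. Taking $r=p^m$ shows that the action is faithful, that $a_m=cp^m$ and that $b_m=ncp^m$. This proves (1).

Take $m \gg 0$ and $N=(p-1)cp^m$. The function $r \mapsto rc-N\val_p(r)$ is now minimal exactly at $p^m$ and $p^{m+1}$. By (\ref{carry}), the graded ring of $B_{[N,N]}$ for $w_N$ is $(\gr F)[\varpi^{\pm 1}]$, where $\varpi$ is the leading term of $p$. By (\ref{logexp}), the leading term of $\Delta$ in the basis $(\log \sigma_i)_i$ is
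\[ \varpi^{-mn} \cdot \det\left(\alpha^{(p^m)}+\alpha^{(p^{m+1})}/\varpi\right), \]
which has $n$ distinct nonzero roots in $\varpi$. On the other hand, $\Delta$ is a unit times a product of elements $p-[a]$, and the leading term of a unit is a monomial. Hence $\Delta$ lies in $n$ distinct maximal ideals of $B_{[N,N]}$. They belong to distinct $\phi$-orbits, which proves (2).
\end{proof}

\subsection{A rigidity theorem}
\label{subrig}

We assume from now on that $\cD$ is reduced. Let $F'$ be a complete algebraically closed extension of $F$. We say that an isometric embedding $\tau : F \to F'$ \emph{preserves} $\cD$ if it permutes the lines $\eps_i^{\Qp}$, and that it is \emph{$\delta$-close to the identity} if $\val(\tau(f)-f) \geq \val(f)+\delta$ for all $f \in E$.

\begin{theo}
\label{rigid}
There exists $\delta>0$, independent of $F'$, such that if $\tau$ preserves $\cD$ and is $\delta$-close to the identity, then the restriction of $\tau$ to $E$ belongs to $\Gamma$.
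\end{theo}

We will write $\tau$ as $\exp(\sum_i z_i\nabla_i)$ for some functions $z_i$, and then show that these are global functions on the curve, hence constants. The first step rests on the following lemma, which is a form of K.~Saito's criterion for free divisors \cite{S80}. Fix $N \gg 0$ and let $I=[N,pN]$.

\begin{lemm}
\label{saito}
We have $\nabla_i(\Delta)=\mu_i\Delta$ with $\mu_i \in \cR_I$, and the sequence
\[ 0 \to B_I^n \xrightarrow{z \mapsto (z\Xi,\ z\mu)} B_I^{n} \oplus B_I \xrightarrow{(a,b) \mapsto \sum_j a_j\partial_j(\Delta)-b\Delta} B_I \to 0 \]
is split exact.
\end{lemm}

\begin{proof}
We have $\nabla_1 \wedge \cdots \wedge \nabla_n=\Delta \cdot \partial_1 \wedge \cdots \wedge \partial_n$. Taking the Lie derivative along $\nabla_i$ gives the first claim, with $\mu_i=\operatorname{Tr}(\operatorname{ad}\nabla_i)+\sum_j \partial_j(\Xi_{ij})$. Thus $\Xi \cdot \partial\Delta=\Delta \cdot \mu$, and the sequence is a complex. By Cramer's rule, the maximal minors of the matrix $(\Xi \mid \mu)$ are $\Delta$ and the $\partial_j(\Delta)$, up to sign. It is enough to show that they generate the unit ideal.

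Let $y$ be a maximal ideal of $B_I$ that contains $\Delta$. The prime ideal $y \cap \cR_I$ is nonzero, hence generated by an irreducible polynomial $\pi(X_n)$. Since $\cD$ is reduced, $\pi^2$ does not divide $\Delta$. Since $\Lambda[1/p]$ has characteristic zero, $\partial_n(\Delta) \notin y$.
\end{proof}

\begin{proof}[Proof of theorem \ref{rigid}]
Let $B'_J=B_J(F')$ for any interval $J$. We use the inverse function theorem in the following form. A system of power series over $B_J$ that converges near $0$, and has no constant term and an invertible linear part, has an inverse of the same kind. It therefore induces a bijection between neighborhoods of $0$ with coordinates in $B'_J$, and their size does not depend on $F'$. Below, ``small'' refers to bounds of this kind.

The embedding $\tau$ induces a map $\cR_I \to B'_I$. By (\ref{close}), lemma \ref{taylortwo} applies to it. Let $a=(\tau(X_j)/X_j-1)_j$. The series $X_j=\sum_r p^r[f_r]$, with $f_r \in E^{1/p^r}$, converges in $B_I$. Hence $w_I(a) \to +\infty$ as $\delta \to +\infty$, uniformly in $\tau$. Since $\tau$ preserves $\cD$, formula (\ref{factor}) shows that $\tau(\Delta)=\Delta \cdot (1+b)$ with $b \in B'_I$. By lemma \ref{taylortwo} and the multiplicativity of the valuations $w_{N'}$, we have $w_I(b) \geq w_I(a)$. For $\delta \gg 0$, the pair $(a,b)$ is therefore a small zero of the series
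\[ Q(a,b)=\sum_\ibf D_\ibf(\Delta)a^\ibf-\Delta \cdot (1+b). \]

For $z \in (B'_I)^n$ small, let $\beta_z : \cR_I \to B'_I$ be the ring homomorphism $\exp(\sum_i z_i\nabla_i)$, where the $z_i$ are treated as constants when the series is expanded. Lemma \ref{taylortwo} applies to $\beta_z$. By lemma \ref{saito}, $\beta_z(\Delta)/\Delta$ is given by the convergent series $\exp(\sum_i z_i(\nabla_i+\mu_i))(1)$. Let
\[ \Psi(z)=\left(\beta_z(X)/X-1,\ \beta_z(\Delta)/\Delta-1\right), \]
so that $Q(\Psi(z))=0$. The linear parts of $\Psi$ and $Q$ are the two maps of lemma \ref{saito}. Let $\Pi$ be a linear retraction of the first one. By the inverse function theorem for $\Pi \circ \Psi$, there is a small $z$ such that $\Pi(\Psi(z))=\Pi(a,b)$. By the inverse function theorem for $(\Pi,Q)$, we then have $\Psi(z)=(a,b)$. Lemma \ref{taylortwo} now implies that $\tau=\beta_z$ on $\cR_I$, and hence on $\cR_{[N,N]}$ and $\cR_{[pN,pN]}$.

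Apply $\phi$ to the equality $\tau(X)=\beta_z(X)$ in $B'_{[N,N]}$. Since $\phi$ commutes with $\tau$ and with the $\nabla_i$, we get
\[ \beta_{\phi(z)}(\phi(X))=\tau(\phi(X))=\beta_z(\phi(X)) \quad \text{in } B'_{[pN,pN]}. \]
The linear part of $z \mapsto \beta_z(\phi(X))/\phi(X)$ is $\phi(\Xi)$. Its determinant is nonzero and $w_{pN}$ is multiplicative, so that $w_{pN}(z\phi(\Xi))-w_{pN}(z)$ is bounded above. This map is therefore injective on small elements, and $\phi(z)=z$ in $B'_{[pN,pN]}$. By theorem \ref{ffcurve} (3), $z \in \Qp^n$.

Since $z$ is small, $\beta_z$ is the action of an element $g$ of $\Gamma$. If $f \in E$, then $\tau(\hat{f})=g(\hat{f})$ in $W(F')$, and reducing modulo $p$ gives $\tau(f)=g(f)$.
\end{proof}

\subsection{The Galois group of the action}
\label{subgal}

\begin{theo}
\label{winten}
Assume that $\cD$ is reduced and that $k$ is finitely generated over a perfect field $k_0$. Let $\cG$ be the group of isometric $k_0$-automorphisms of $F$ that preserve $\cD$.
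\begin{enumerate}
\item The algebraic closure of $k_0(\eps_1,\dots,\eps_n)$ is dense in $F$.
\item The group $G$ is a subgroup of finite index of $\cG$.
\end{enumerate}
\end{theo}

\begin{proof}
Let $S$ consist of $t$ and of finitely many nonzero generators of $k$ over $k_0$. An isometric $k_0$-embedding $\tau$ is $\delta$-close to the identity as soon as $\val(\tau(s)/s-1) \geq \delta$ for all $s \in S$. Take $\delta$ as in theorem \ref{rigid}.

Suppose that (1) is false. Adjoining the elements of $S$ one at a time, we find a complete algebraically closed field $F_1 \subsetneq F$ containing $k_0$ and the $\eps_i$, and an element $s$, such that the algebraic closure of $F_1(s)$ is dense in $F$. The number $r=\sup_{a \in F_1}\val(s-a)$ is finite. Choose $F' \neq F$, and $b \in F' \setminus F$ with $\val(b)>r$. Factoring polynomials into linear terms shows that the $F_1$-embedding $\tau : s \mapsto s+b$ satisfies $\val(\tau(f)-f) \geq \val(f)+\val(b)-r$ on $F_1(s)$, and hence on its completion $L$.

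Every extension of $\tau$ to the algebraic closure of $L$ is isometric, and so extends to $F$. The elements of $S$ can be approximated as well as we like in a finite separable extension $L(\zeta)$. By continuity of roots, if $\val(b) \gg 0$ we can choose $\tau(\zeta)$ so near $\zeta$ that $\tau$ is $\delta$-close to the identity. Since $\tau$ fixes the $\eps_i$, theorem \ref{rigid} implies that $\tau(E)=E$, and hence that $\tau(F)=F$. This is absurd since $\tau(s) \notin F$, and (1) follows.

The group $G$ fixes $k_0$, because $k_0$ is perfect and $\Gamma$ acts trivially modulo $t$. Hence $G \subset \cG$ by theorem \ref{divisor}. The elements of $F$ whose $\cG$-orbit is relatively compact form a closed subfield, which is algebraically closed by continuity of roots. It contains $k_0$. It also contains $\eps_i$, whose orbit lies in finitely many sets of the form $\eps^{\Zp^\times}$ because $\cG$ preserves $\val(\eps_i-1)$. By (1), this subfield is $F$. The elements $\tau$ of $\cG$ such that $\val(\tau(s)/s-1) \geq \delta$ for all $s \in S$ therefore form a subgroup of finite index. It is contained in $G$ by theorem \ref{rigid}.
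\end{proof}

\begin{rema}
If $n=1$, then $\cD$ is a single point $y$ and we can take $k_0=k$. By (1), $C_y$ is the completed algebraic closure of $W(k)[1/p]$, so that $\cG$ is the absolute Galois group of $W(k)[1/p]$. By (2), $G$ is the absolute Galois group of a finite extension $K$. The subgroup $H$ cuts out an extension $K_\infty/K$ with group $\Gamma$, whose tilt is $F^H=\et$. This is Wintenberger's theorem in characteristic zero, stated for tilts.
\end{rema}

\section{Simple groups}
\label{secsim}

We return to an arbitrary ordinary action, and study the kernel of $\rho$.

\subsection{Isotropy subalgebras}
\label{subiso}

The following lemma is classical.

\begin{lemm}
\label{codim}
Let $\mathfrak{s}$ be a simple Lie algebra of rank $r$ over an algebraically closed field of characteristic zero. A proper subalgebra of $\mathfrak{s}$ has codimension at least $r$. If the codimension is $r$, then $\mathfrak{s}=\mathfrak{sl}_{r+1}$ and the subalgebra is the stabilizer of a line or of a hyperplane.
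\end{lemm}

\begin{proof}
A maximal subalgebra $\hfr$ is algebraic, and is either parabolic or reductive (\cite{Bou}, VIII, \S 10). If it is reductive of codimension $e$, it acts faithfully and orthogonally on $\mathfrak{s}/\hfr$. Then $r(r+2) \leq \dim \mathfrak{s} \leq e(e+1)/2$, so that $e>r$. If it is parabolic, its codimension is the number of positive roots that involve a given simple root. Each of the $r$ paths of the Dynkin diagram that start at this vertex gives such a root. If there are no others, the highest root is one of them, and the vertex is an end of a diagram of type $A_r$.
\end{proof}

\begin{prop}
\label{isotropy}
If $\gfr$ is absolutely simple of rank $r$, then $r \leq n$. If $r=n$, then $\rho$ is surjective, and at each closed point $y$ its kernel is the stabilizer of a line or of a hyperplane in $\gfr \otimes C_y \simeq \mathfrak{sl}_{n+1}(C_y)$.
\end{prop}

\begin{proof}
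Represent $y$ by a maximal ideal of $B_I$ with $\min I \gg 0$. The ring homomorphism $\cR_I \to C_y\dcroc{u_1,\dots,u_n}$ given by $f \mapsto \sum_\ibf \theta_y(D_\ibf f)u^\ibf$ is injective, because a nonzero function on an annulus has zeros of finite order. It intertwines $\partial_j$ and $(1+u_j) \cdot \partial/\partial u_j$. We get a nonzero, hence injective, homomorphism from $\gfr \otimes C_y$ to the Lie algebra of formal vector fields in $n$ variables. The kernel $\hfr_y$ of $\rho$ at $y$ consists of the fields that vanish at $u=0$. It is thus a subalgebra of codimension at most $n$.

If $\hfr_y$ is a proper subalgebra, we apply lemma \ref{codim}. Otherwise, taking linear parts gives a map $\gfr \otimes C_y \to \mathfrak{sl}_n(C_y)$. This map is nonzero, since the fields that vanish to order two form a residually nilpotent algebra. In this case $r \leq n-1$.
\end{proof}

\subsection{The case of maximal rank}
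\label{submax}

\begin{theo}
\label{simple}
If the action is ordinary and $\gfr$ is absolutely simple, the rank of $\gfr$ is at most $n$. If it is equal to $n$, then $\gfr \simeq \mathfrak{sl}_1(D)$, where $D$ is a central division algebra over $\Qp$ of invariant $\pm 1/(n+1)$.
\end{theo}

\begin{proof}
By prop \ref{isotropy}, we can assume that $\gfr$ is a form of $\mathfrak{sl}_{n+1}$ and that $\rho$ is surjective. The kernel $\hfr$ of $\rho$ defines a morphism from the integral scheme $\cX$ to the $\Qp$-variety of the subalgebras of $\gfr$ that stabilize a line or a hyperplane. If $n \geq 2$, this variety has two geometric components, which are exchanged by the Galois group if $\gfr$ is an outer form. Since $\Qp$ is the ring of global functions on $\cX$, the form $\gfr$ is inner. Hence for every $n \geq 1$ we have $\gfr=\mathfrak{sl}_1(D)$, where $D$ is a central simple algebra of degree $n+1$.

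By chapter 8 of \cite{FF18}, there is a semistable bundle $\cV$ of rank $n+1$ on $\cX$ such that $D \otimes \OO_\cX=\mathcal{E}nd(\cV)$, and the invariant of $D$ is $\pm \deg(\cV)/(n+1)$. After possibly replacing $\cV$ by its dual, $\hfr$ is the stabilizer of a line subbundle $\mathcal{L}$ of $\cV$. Therefore $\OO(1)^n \simeq \mathcal{H}om(\mathcal{L},\cV/\mathcal{L})$. Taking degrees, we find $n=\deg(\cV)-(n+1)\deg(\mathcal{L})$, so that $\deg(\cV) \equiv -1$ modulo $n+1$.
\end{proof}

\begin{rema}
For $n \geq 2$, the rank $n-1$ occurs by example \ref{exsen}. The group $\OO_D^\times/\Zp^\times$ acts on the mod $p$ Lubin--Tate deformation ring of height $n+1$, which is a power series ring in $n$ variables. We have not checked that this gives an ordinary action. Does every ordinary action of rank $n$ come from it, in the sense of theorem \ref{winten}?
\end{rema}

\end{document}
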